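\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Sig}[1]{\ensuremath{\Sigma^p_{#1}}}
\newcommand{\Pip}[1]{\ensuremath{\Pi^p_{#1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fq}{\mathbb{F}_q}

\title{Minimality in Logic:\\ Classical and Non-Monotonic Reasoning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Telling sets of $m$ clauses that can be rewritten with $m^\eps$ literals from
those that need $m-m^\eps$ clauses is proved \Sig2-hard in classical logic, and
\Sig3-hard under circumscription and default logic. The same technique shows,
without complexity assumptions, that CNF and DNF formulae have no polynomial
certificates: the cost of properly learning them from membership and equivalence
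queries is $2^{\tilde\Theta(\sqrt n)}$.
\end{abstract}

\section{Introduction}

This paper is about how small a set of clauses can be made without changing its
meaning, when the meaning is given by classical logic, by circumscription
\cite{McC80} or by default logic \cite{Rei80}. Liberatore \cite{Lib05a,Lib05b}
analyzed whether such a theory is redundant, that is, whether it can be shortened
by deleting clauses. Here any rewriting into clauses is allowed. In the classical
case this is the minimization problem of Quine \cite{Qui52}. It has been studied
for CNF and DNF \cite{Uma99,Uma01}, for Horn formulae \cite{HK93,BG14,BCM26}, and
for arbitrary expressions \cite{MS72,BU11,Jaa26}. We know of no earlier
classification for circumscription.

Deleting clauses is the practical substitute for minimization. Classical logic and
circumscription have the local redundancy property \cite{Lib05b}, so an irredundant
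subset can be reached one clause at a time with an equivalence test. For Horn
formulae over $n$ variables, redundancy elimination comes within a factor $n-1$ of
the minimum \cite{HK93}. The question is whether equivalence tests, used in this or
in any other way, give a comparable guarantee in general. We prove that they give
essentially none, unless the polynomial hierarchy collapses.

The complexity results are the following. For every $\eps>0$, it is \Sig2-hard to
tell whether a formula of $m$ clauses is equivalent to one of $m^\eps$ literals or
only to formulae of at least $m-m^\eps$ clauses. The minimum size is therefore
\Sig2-hard to approximate within $N^{1-\eps}$, where $N$ is the length of the
input. This exponent is optimal, since returning the input achieves the factor $N$.
Umans \cite{Uma99} proved hardness within $N^\delta$ for a specific constant
$\delta<1$. The exponent $1-\eps$ was reached for related problems such as succinct
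set cover \cite{TUZ07} but, to our knowledge, not for minimization itself. Under
circumscription we prove that minimization is \Sig3-complete, one level above
redundancy, and that it is \Sig3-hard with the same gap. The hardness carries over
to the background theory of a default theory, even if all defaults are normal and
prerequisite-free.

We also settle whether being large can be certified. A clause is shown to be
irredundant by one assignment. Can polynomially many assignments show that a
function needs more than $s$ clauses, at least when it needs far more? By
\cite{HPRW96,Heg95}, this is the same as asking whether CNF (or DNF) formulae can
be learned from polynomially many membership and equivalence queries, using
hypotheses of the same form and of polynomial size. Negative answers were known for
equivalence queries alone \cite{Ang90}, for hypotheses not much larger than the
target \cite{HR05}, and for time-bounded learners under a complexity assumption
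\cite{Fel09}. As far as we know, the general question has remained open since
\cite{HPRW96}. We prove an unconditional lower bound of
$2^{\Omega(\sqrt{n/\log n})}$, which is tight up to logarithmic factors in the
exponent.

All lower bounds come from one technique. A computation is written as clauses in
such a way that its auxiliary variables are of no use to any other small set of
clauses. The ingredients are known. Multiplying secrets that are split into shares
comes from private circuits \cite{ISW03}, and the property we obtain is a relative
of zero-knowledge PCPs \cite{KPT97}. Flows on graphs are from Tseitin \cite{Tse68},
and replacing a variable by the parity of two is common in proof complexity
\cite{Ben09}. Cryptographic proofs were used to pass from partial to total
functions in circuit minimization by Ilango \cite{Ila23}. Creating gaps in the
polynomial hierarchy with dispersers and codes is due to Umans \cite{Uma99} and to
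Mossel and Umans \cite{MU02}. The step to circumscription uses the saturation of
Eiter and Gottlob \cite{EG93}.

\section{Preliminaries}

A \emph{formula} is a finite set of non-tautological clauses. Every instance comes
with a finite alphabet, and the formulae compared with it are over that alphabet.
An assignment is identified with the set of variables it makes true. A clause
\emph{excludes} the assignments in which it is false. A \emph{term} is a consistent
set of literals, read as a conjunction. The number of clauses of $\Pi$ is $|\Pi|$,
and its \emph{length} is the number of occurrences of literals. Logarithms are in
base two. By negation, all results about classical logic also hold for DNF.

\begin{definition}[Minimization]
Given a notion of equivalence, minimization is the problem of deciding, for a
formula $\Pi$ and an integer $k$, whether $\Pi$ is equivalent to a formula of size
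at most $k$. Size is either the number of clauses or the length.
\end{definition}

\begin{definition}[Gap problem]
Let $0<\eps<1/2$. A formula of $m$ clauses is \emph{compressible} if it is
equivalent to a formula of length at most $m^\eps$. It is \emph{incompressible} if
all formulae equivalent to it have at least $m-m^\eps$ clauses. The $\eps$-gap
problem is hard for a class if every problem in the class has a polynomial-time
reduction mapping positive instances to compressible formulae and negative
instances to incompressible ones.
\end{definition}

We reduce from the validity of $\exists W\forall Y.F$ and of
$\exists W\forall Y\exists Z.F$, where $F$ is a Boolean expression. These problems
are complete for \Sig2 and \Sig3, respectively \cite{Wra76}. We also use the list
decoding of Reed--Solomon codes. The \emph{graph} of a polynomial $f$ over the
field $\Fq$ is the set $\{(i,f(i))\mid i\in\Fq\}$.

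\begin{theorem}[\cite{Sud97,GS99}]\label{gs}
Given $S\subseteq\Fq^2$ and integers $d\ge1$ and $t>\sqrt{d|S|}$, all polynomials
of degree at most $d$ whose graph has at least $t$ points in $S$ can be listed in
deterministic time polynomial in $q$.
\end{theorem}

Consider a graph with arbitrarily oriented edges, and let each vertex have a
\emph{charge}, an integer modulo $r$. A \emph{flow} gives each edge a value modulo
$r$ so that, at every vertex, the outgoing total minus the incoming total equals
the charge. We only use grids. The vertices of the $k\times k$ grid are the pairs
$(\alpha,\beta)$ with $1\le\alpha,\beta\le k$, and its edges join consecutive
vertices of a row or of a column.

\begin{lemma}\label{flow}
In a connected graph, a flow exists if and only if the charges sum to zero. If two
such assignments of charges differ only on the vertices of a connected subgraph,
every flow for the first can be turned into a flow for the second by changing only
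edges of this subgraph.
\end{lemma}

\begin{proof}
Each edge contributes opposite amounts to its two ends, so the sum must be zero.
Conversely, give the value zero to all edges outside a spanning tree, and set the
edges of the tree from the leaves up. The condition at the root follows from the
others because the sum is zero. For the second claim, take a flow in the subgraph
for the difference of the charges and add it to the given flow.
\end{proof}

\section{Propositional Logic}

\subsection{Making Variables Useless}

The usual translation of a circuit into clauses has a variable for each gate. This
defeats lower bounds on size: if some gate tells the models to be kept from those
to be removed, one unit clause does the whole job. We give a translation whose new
variables do not help in this way.

Let $R$ be a circuit whose inputs are divided into \emph{visible} and \emph{hidden}
ones. A \emph{solution} is an assignment to the inputs that $R$ accepts. We may
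assume that all gates are binary NAND gates. Let $g_1,g_2,\ldots$ be the inputs and
the gates. The solutions, extended with the values of the gates, are described by
equations modulo two of the form
\begin{equation}\label{gate}
g_ig_j+\lambda g_k+1=0,\qquad \lambda\in\{0,1\}.
\end{equation}
There is one with $\lambda=1$ for each gate $g_k$ with inputs $g_i$ and $g_j$.
There is one more with $\lambda=0$ in which $g_i$ and $g_j$ are both the output.

\begin{definition}
For an integer $T\ge2$, the system $H_0(R,T)$ contains the visible inputs of $R$
and the following \emph{auxiliary} variables and constraints, all modulo two.
\begin{enumerate}
\item Each $g_i$ has $T$ \emph{shares} $g_{i,1},\ldots,g_{i,T}$.
\item Each visible input $g_i$ has $T$ \emph{partial sums}
$h_{i,1},\ldots,h_{i,T}$, which satisfy $h_{i,1}=g_{i,1}$,
$h_{i,\alpha}=h_{i,\alpha-1}+g_{i,\alpha}$ for $\alpha>1$, and $h_{i,T}=g_i$.
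\item Each equation (\ref{gate}) has its own $T\times T$ grid, with a variable for
every edge. These variables must be a flow for the charges
\[
c(\alpha,\beta)=g_{i,\alpha}\,g_{j,\beta}+[\alpha=\beta]\,\lambda g_{k,\alpha}
+[\alpha=\beta=1],
\]
where a bracket is $1$ if its condition holds and $0$ otherwise.
\end{enumerate}
\end{definition}

A model of this system is \emph{decoded} by giving each $g_i$ the sum of its
shares. By the second item, decoding preserves the visible inputs. The charges of a
grid sum to the left-hand side of its equation. By Lemma~\ref{flow}, every model is
decoded into a solution, and every solution is the decoding of some model.

The next lemma shows that a few auxiliary variables say nothing about the solution,
except that a partial sum may say something about its own visible input.

\begin{lemma}\label{repair}
Let $M$ be a model of $H_0(R,T)$, and let $A$ be a set of fewer than $T$ auxiliary
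variables. Let $\xi$ be a solution that agrees with $M$ on every visible input
having a partial sum in $A$. Then some model of $H_0(R,T)$ is decoded into $\xi$
and agrees with $M$ on $A$.
\end{lemma}

\begin{proof}
Give the index $\alpha$ to the shares $g_{i,\alpha}$ and, in all grids, to the
edges lying in row $\alpha$ or in column $\alpha$. Every share and every edge has
exactly one index. Since $|A|<T$, some $\tau\in\{1,\ldots,T\}$ is not the index of
any variable of $A$.

Extend $\xi$ to the gates. For every $g_i$ whose value in $\xi$ differs from its
decoded value in $M$, flip the share $g_{i,\tau}$. If $g_i$ is visible, also flip
$g_i$ and recompute its partial sums. By assumption, none of these sums is in $A$.

In each grid, the charges have changed only in row $\tau$ and column $\tau$. They
still sum to zero because $\xi$ is a solution. This row and this column form a
connected subgraph, all of whose edges have index $\tau$. By Lemma~\ref{flow}, the
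flow can be restored by changing only these edges. No variable of $A$ has changed.
\end{proof}

It remains to deal with clauses that mention many auxiliary variables. We make them
exclude very few models.

\begin{definition}
The formula $H(R,T)$ is obtained from $H_0(R,T)$ by replacing each auxiliary
variable $a$ with the parity of two new variables, the \emph{halves} of $a$, and
writing each constraint as a set of clauses.
\end{definition}

Each constraint has at most fourteen variables after the replacement. Therefore,
$H(R,T)$ is built in time polynomial in $T$ and the size of $R$. Its models are the
\emph{splittings} of the models of $H_0(R,T)$, and they are decoded accordingly.

\begin{lemma}\label{useless}
Let $G$ be a set of solutions of $R$, and let $\nu$ be a probability distribution
on solutions. Suppose that every clause over the visible inputs that is true in all
of $G$ is false with probability at most $\delta$ under $\nu$. Let $\Psi$ be a
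formula that is
\begin{enumerate}
\item true in all models of $H(R,T)$ that are decoded into $G$, and
\item false in all models of $H(R,T)$ that are decoded into the support of $\nu$.
\end{enumerate}
Then $|\Psi|\ge\min(2^T,1/\delta)$.
\end{lemma}

\begin{proof}
For each solution $\xi$, fix a model $M_\xi$ of $H_0(R,T)$ that is decoded into it.
Draw $\xi$ from $\nu$ and take a uniformly random splitting of $M_\xi$. The result
always falsifies $\Psi$. It is therefore enough to prove that each $\gamma\in\Psi$
excludes it with probability at most $\max(2^{-T},\delta)$.

Let $A$ be the set of auxiliary variables that have a half in $\gamma$, and choose
one such half for each. Given $\xi$, the chosen halves are uniform and independent.
Hence, for every $\xi$,
\begin{equation}\label{halves}
\Pr[\gamma\mbox{ is false}\mid\xi]\le2^{-|A|}.
\end{equation}
This proves the claim if $|A|\ge T$.

Assume $|A|<T$. Let $J$ be the set of visible inputs that occur in $\gamma$ or have
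a partial sum in $A$. Suppose that $\gamma$ is false in some splitting of $M_\xi$.
Then no $\xi'\in G$ agrees with $\xi$ on $J$. Otherwise, Lemma~\ref{repair} gives a
model that is decoded into $\xi'$ and agrees with $M_\xi$ on $A$. Splitting the
variables of $A$ as before makes $\gamma$ false in it, against the first assumption
on $\Psi$.

Thus $\gamma$ can be false only if the restriction of $\xi$ to $J$ falsifies the
visible literals of $\gamma$ and extends to no element of $G$. At most $|A|$
variables of $J$ do not occur in $\gamma$, so at most $2^{|A|}$ assignments to $J$
have these two properties. The clause that negates any one of them is true in all
of $G$, so each has probability at most $\delta$. By (\ref{halves}), $\gamma$ is
false with probability at most $2^{|A|}\cdot\delta\cdot2^{-|A|}=\delta$.
\end{proof}

\subsection{Separating Assignments by Clauses}\label{separating}

By Lemma~\ref{useless}, it is enough to find two sets of assignments that few
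clauses can separate exactly when a QBF is valid. The same construction serves
classical logic and circumscription. We write the QBF as
$\exists W\forall Y.P(W,Y)$, where $P$ is either $F$ or $\exists Z.F$.

Let $d=|W|\ge1$, let $b\ge2$ be a parameter, and let $q$ be a prime with
$4db<q\le8db$. For $w\in\{0,1\}^d$ and $c\in\Fq$, let $L(w,c)$ be the graph of the
polynomial $c+w_1t+\cdots+w_dt^d$. For each fixed $w$, the $q$ graphs $L(w,c)$
partition $\Fq^2$.

The \emph{list} of a set $S\subseteq\Fq^2$ consists of all $w$ such that
$L(w,c)\subseteq S$ for some $c$. If $|S|\le bq$, then $q>\sqrt{d|S|}$, and
Theorem~\ref{gs} computes this list in time polynomial in $q$. We write it as
$w^1,w^2,\ldots$ in lexicographic order, and let $\ell$ be a polynomial bound on
its length.

\begin{definition}
A \emph{configuration} consists of a set $S\subseteq\Fq^2$, a vector
$v\in\{0,1\}^b$, and assignments $y^1,\ldots,y^\ell$ to $Y$. It is
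\begin{description}
\item[bad] if $v$ has odd parity and $S$ misses fewer than $q$ points of $\Fq^2$;
\item[a candidate] if $v$ has even parity and $|S|\le bq$;
\item[good] if it is a candidate and $P(w^j,y^j)$ is false for every $w^j$ in the
list of $S$.
\end{description}
Its visible variables are $v_1,\ldots,v_b$ and a variable $x_p$ for each
$p\in\Fq^2$, which is true when $p\in S$. The bits of $y^1,\ldots,y^\ell$ are
hidden.
\end{definition}

Good and bad configurations can always be separated by the parity of $v$. We denote
by $\Theta$ the set of the $2^{b-1}$ clauses over $v_1,\ldots,v_b$ that each
exclude one odd vector. The next two lemmas show that a much smaller separator
exists if the QBF is valid, and that otherwise $\Theta$ is optimal.

\begin{lemma}\label{valid}
If the QBF is valid, there is a formula $\Delta$ of length $q^2$ over the visible
variables that is true in all good configurations and false in all bad ones.
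\end{lemma}

\begin{proof}
Let $w$ be such that $P(w,y)$ holds for all $y$, and define
\[
\Delta=\Big\{\bigvee_{p\in L(w,c)}\neg x_p\ \Big|\ c\in\Fq\Big\}.
\]
This formula is false exactly when $w$ is in the list of $S$. That cannot happen in
a good configuration, by the choice of $w$. In a bad configuration, $S$ misses
fewer than $q$ points, and so it contains one of the $q$ disjoint graphs $L(w,c)$.
\end{proof}

\begin{lemma}\label{invalid}
If the QBF is not valid, there is a distribution $\nu$ on bad configurations such
that every clause over the visible variables that is true in all good
configurations is false with probability at most $2^{1-b}$.
\end{lemma}

\begin{proof}
Choose $v$ uniformly among the odd vectors. Obtain $S$ by removing from $\Fq^2$ a
sequence of $q-1$ independent uniform points. Set all hidden bits to false.

Let $\gamma$ be true in all good configurations. If it mentions all of
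$v_1,\ldots,v_b$, it is false for at most one value of $v$, and the claim holds.
Otherwise, some even vector falsifies all its literals over these variables. Let
$S_\gamma=\{p\mid\neg x_p\in\gamma\}$. This even vector and the set $S_\gamma$
together falsify $\gamma$.

Suppose that $|S_\gamma|\le bq$. Since the QBF is not valid, each $w^j$ in the list
of $S_\gamma$ has some $y^j$ for which $P(w^j,y^j)$ is false. This gives a good
configuration that falsifies $\gamma$, a contradiction. Hence $|S_\gamma|>bq$. The
clause is false only if all removed points avoid $S_\gamma$, and this has
probability at most
\[
(1-b/q)^{q-1}\le e^{-b(q-1)/q}\le2^{-b}.\qedhere
\]
\end{proof}

\subsection{Complexity of Formula Minimization}

We now combine the two constructions.

\begin{theorem}\label{classical}
For every $\eps$, the $\eps$-gap problem for classical equivalence is \Sig2-hard.
\end{theorem}

\begin{proof}
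Consider a QBF $\exists W\forall Y.F$ of size $n$, and let $b\le n$. Since $P=F$,
both good and bad configurations are recognized in polynomial time. Let $R$ be a
circuit that accepts exactly these two kinds of configurations, and define
\[
H=H(R,b),\qquad \Pi=H\cup\Theta.
\]
Every model of $H$ is decoded into a good or a bad configuration. The models of
$\Pi$ are those of the first kind.

If the QBF is valid, Lemma~\ref{valid} shows that $\Delta$ and $\Theta$ have the
same value in every model of $H$. Therefore, $\Pi$ is equivalent to $H\cup\Delta$.

If the QBF is not valid, let $\Psi$ be equivalent to $\Pi$. Apply
Lemma~\ref{useless} to the set of good configurations and the distribution of
Lemma~\ref{invalid}. It gives $|\Psi|\ge\min(2^b,2^{b-1})=2^{b-1}$.

It remains to choose $b$. As long as $b\le n$, the formula $H\cup\Delta$ has length
at most $n^\kappa$ for an absolute constant $\kappa$. Let
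$b=\lceil(\kappa/\eps)\log n\rceil+1$. By padding the QBF, we may assume $b\le n$.
The formula $\Pi$ is built in polynomial time, and its number of clauses $m$
satisfies
\[
n^{\kappa/\eps}\le2^{b-1}\le m\le2^{b-1}+n^\kappa.
\]
Hence $n^\kappa\le m^\eps$ and $2^{b-1}\ge m-m^\eps$. The formula $\Pi$ is
compressible in the first case and incompressible in the second.
\end{proof}

The clauses of $\Theta$ have $b=O(\log m)$ literals, so $\Pi$ has length
$N=O(m\log m)$. The ratio between the two cases is at least $N^{1-2\eps}$ for large
$m$, under both measures of size. Since $\eps$ is arbitrary, we obtain the
following.

\begin{corollary}\label{approx}
For every $\eps>0$, the minimum number of clauses and the minimum length of a
formula equivalent to a given one of length $N$ are \Sig2-hard to approximate
within $N^{1-\eps}$.
\end{corollary}

Each clause of $\Theta$ is the only clause of $\Pi$ that excludes the models of $H$
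having a certain odd vector $v$. Every equivalent subset of $\Pi$ therefore
contains $\Theta$, whether or not the QBF is valid. The compressible formulae of
this reduction are almost irredundant.

\subsection{Certificates of Size}

A set of assignments \emph{certifies} that a Boolean function needs more than $s$
clauses if no formula of at most $s$ clauses agrees with the function on this set.
Formulae have \emph{polynomial certificates} \cite{HPRW96} if there is a polynomial
$p$ such that every function of $n$ variables that needs more than $p(n,s)$ clauses
has a certificate for $s$ of at most $p(n,s)$ assignments.

We show that this is false. A direct construction with a single grid gives a better
bound than Lemma~\ref{useless} would.

\begin{theorem}\label{nocert}
For every power of two $k\ge16$ there is a function $\Phi$ of $n$ variables, where
$k^2\le n\le9k^2\log k$, such that:
\begin{enumerate}
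\item every formula expressing $\Phi$ has at least $2^{k/8}$ clauses;
\item on every set of at most $2^{k/8}$ assignments, $\Phi$ agrees with some
formula of at most $n^9$ clauses.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r=k^2/2$. Take a variable $x_p$ for each vertex $p$ of the $k\times k$ grid.
The charge of $p$ is $x_p$ modulo $r$, except that $k$ is subtracted at the vertex
$(1,1)$. The value of each edge is written with $\log r$ bits, and each bit is the
parity of two variables. The total number $n$ of variables is within the stated
bounds.

Let $H$ state that the edge values are a flow. The condition at a vertex involves
at most $8\log r+1$ variables. Hence $|H|\le2k^2r^8=k^{18}/128$.

By Lemma~\ref{flow}, an assignment to the variables $x_p$ extends to a model of $H$
if and only if the number of true ones is $k$ modulo $r$. This number is then $k$
or $k+r$, and we call the model \emph{light} or \emph{heavy} accordingly. Let
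$\Phi$ be true exactly in the heavy models of $H$.

We prove the first claim. Draw a light model as follows: choose the $k$ true
variables $x_p$ uniformly, fix a flow for them, and split each bit uniformly. Let
$\gamma$ be a clause that is true in all heavy models. It is enough to show that
$\gamma$ is false with probability at most $2^{-k/8}$. There are three cases.

If $\gamma$ mentions variables of at least $k/8$ edges, the bound follows from the
random splitting, as in (\ref{halves}).

If $\gamma$ contains at least $k^2/8$ positive literals $x_p$, all of them are
false with probability at most $(7/8)^k\le2^{-k/8}$.

In the remaining case, we show that $\gamma$ excludes no light model at all.
Suppose that it excludes one. Call a row or a column \emph{free} if $\gamma$
mentions none of its edges. More than $7k/8$ rows are free, and so is some column.
These rows and this column form a connected subgraph. Among the variables $x_p$ of
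the free rows, more than
\[
7k^2/8-k^2/8-k\ge r
\]
are false and do not occur positively in $\gamma$. They do not occur negatively
either, since $\gamma$ is false. Make $r$ of them true. The charges still sum to
zero modulo $r$, so Lemma~\ref{flow} restores the flow by changing only edges of
the subgraph. The result is a heavy model in which $\gamma$ is false, a
contradiction.

We now prove the second claim. Let $C$ be a set of at most $2^{k/8}$ assignments.
Consider the disjunction of $k/2$ variables $x_p$, chosen independently and
uniformly. It excludes a given light model with probability
$(1-1/k)^{k/2}\ge1/2$. It excludes a given heavy model with probability at most
$2^{-k/2}$. Add $k$ independent clauses of this kind to $H$. The probability that
the resulting formula disagrees with $\Phi$ somewhere in $C$ is at most
\[
2^{k/8}\big(2^{-k}+k2^{-k/2}\big)<1.
\]
Some choice therefore agrees with $\Phi$ on $C$. It has at most
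$k^{18}/128+k\le n^9$ clauses.
\end{proof}

The square root implicit in this bound cannot be avoided. Upper bounds of the same
order are known in learning theory \cite{Bsh96,HR05}. We include a short proof in
the form we need. It conditions on a term to make a distribution dense, as in
\cite{GLM16}.

\begin{lemma}\label{cert}
Let $s,t\ge1$ be integers, and let $\Phi$ be a function of $n\ge1$ variables.
Suppose that on every set of at most $2ns+(2n+1)^t$ assignments $\Phi$ agrees with
some formula of at most $s$ clauses. Then $\Phi$ is expressed by a formula of at
most $\lceil2ns(2s)^{n/t}\rceil$ clauses.
\end{lemma}

\begin{proof}
Let $\lambda=(2s)^{1/t}$ and $\delta=\lambda^{-n}/(2s)$. Let $B$ be any nonempty
set of assignments in which $\Phi$ is false. We show that some clause entailed by
$\Phi$ excludes a fraction at least $\delta$ of $B$. The lemma follows by choosing
$\lceil n/\delta\rceil$ clauses greedily.

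Let $\mu$ be uniform on $B$, and let $\rho$ be a term that maximizes
$\mu(\rho)\lambda^{|\rho|}$. Then $\mu(\rho)\ge\lambda^{-n}$, and
$\mu(\sigma\mid\rho)\le\lambda^{-|\sigma|}$ for every term $\sigma$ over the
variables not in $\rho$. Call a clause \emph{large} if it is false with probability
at least $1/(2s)$ under $\mu(\cdot\mid\rho)$.

Draw $2ns$ independent assignments from $\mu(\cdot\mid\rho)$. A fixed tuple of $s$
clauses that are not large excludes all of them with probability at most $4^{-ns}$.
There are at most $3^{ns}$ tuples, so we can fix a sample that no such tuple
excludes entirely. For each term $\sigma$ of at most $t$ literals such that
$\rho\cup\sigma$ is true in a model of $\Phi$, add one such model to the sample.

Some formula of at most $s$ clauses agrees with $\Phi$ on the resulting set, and it
must contain a large clause $\gamma$. Let $\sigma$ negate the literals of $\gamma$
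over the variables not in $\rho$. Then $\rho\cup\sigma$ falsifies $\gamma$. Also
$\mu(\sigma\mid\rho)\ge1/(2s)$, which implies $|\sigma|\le t$. No model of $\Phi$
satisfies $\rho\cup\sigma$, since otherwise the sample would contain one and
$\gamma$ would exclude it. The negation of $\rho\cup\sigma$ is the required clause.
\end{proof}

In exact learning \cite{Ang88}, a deterministic learner has to identify a target
formula. It may ask for the value of the target in an assignment. It may also
propose a hypothesis, and receive a counterexample if this is not equivalent to the
target. The learner is \emph{proper} if its hypotheses and its output are sets of
clauses. Its \emph{cost} is the larger of the number of queries and the number of
clauses in a hypothesis or output. Computation time is not counted.

\begin{corollary}
Every proper learner for formulae of at most $n^9$ clauses over $n$ variables has
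worst-case cost $2^{\Omega(\sqrt{n/\log n})}$. For every polynomial bound on the
number of clauses, cost $2^{O(\sqrt n\log n)}$ is achievable.
\end{corollary}

\begin{proof}
Take the largest power of two $k$ with $9k^2\log k\le n$, and add unused variables
to the function $\Phi$ of Theorem~\ref{nocert}. Suppose that the cost is less than
$2^{k/8}$. Answer all queries according to $\Phi$. This is possible because every
hypothesis is too small to express $\Phi$. So is the output, and we choose one more
assignment on which it differs from $\Phi$. At most $2^{k/8}$ assignments have been
used, so some target of at most $n^9$ clauses agrees with $\Phi$ on all of them.
For this target all answers are correct and the output is wrong.

The upper bound is the halving argument of \cite{HPRW96,Heg95}. Let $s$ bound the
size of the target, and let $t=\lceil\sqrt n\rceil$. Let $\Phi$ be the majority
vote of all formulae of at most $s$ clauses that are consistent with the answers so
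far. By Lemma~\ref{cert}, either $\Phi$ has a formula of $2^{O(\sqrt n\log n)}$
clauses, which we propose, or it has a certificate of that size, which we query.
Unless the proposal is accepted, we find an assignment on which the target differs
from $\Phi$. This discards at least half of the remaining formulae, so $O(ns)$
rounds suffice.
\end{proof}

\section{Circumscription}

Circumscription retains the models of a formula that are minimal under inclusion.
As in \cite{Lib05b}, we write $\Pi\equiv_M\Psi$ if $\Pi$ and $\Psi$ have the same
minimal models. A rewriting now has more freedom than in classical logic, since it
may gain or lose models that are not minimal.

\subsection{Equivalence in Circumscription}

The following standard fact describes this freedom exactly.

\begin{lemma}\label{upward}
$\Pi\equiv_M\Psi$ holds if and only if every model of either formula contains a
model of the other.
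\end{lemma}

\begin{proof}
The second condition says that the two sets of models have the same upward closure.
A family of subsets of a finite set has the same minimal elements as its upward
closure, and these elements determine the closure.
\end{proof}

Equivalence is therefore in \Pip2. Minimization is in \Sig3: it is trivial if the
input already meets the bound, and otherwise we guess a smaller formula and check
equivalence.

\subsection{Complexity of Formula Minimization}

For a QBF with three quantifiers, a circuit can no longer recognize the good
configurations. We let the circuit accept all candidates, and use the minimality of
models to single out the good ones.

\begin{theorem}\label{circ}
For every $\eps$, the $\eps$-gap problem for $\equiv_M$ is \Sig3-hard.
\end{theorem}

\begin{proof}
Consider a QBF $\exists W\forall Y\exists Z.F$ of size $n$, and apply
Section~\ref{separating} with $P=\exists Z.F$. Let $R$ accept exactly the bad
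configurations and the candidates. Let $H=H(R,b)$, and let $V$ be its set of
variables. We call a model of $H$ good, bad or a candidate according to its
decoding.

Being a candidate that is not good is an NP property. It is witnessed by an index
$j$ and an assignment $z$ such that $F(w^j,y^j,z)$ holds. The usual translation of
circuits into clauses gives a formula $\Gamma$ of polynomial size, over $V$ and a
set $E$ of new variables, with the following property: a model of $H$ extends to a
model of $\Gamma$ if and only if it is a candidate that is not good.

Take a new variable $a$, and a new variable $u'$ for each $u\in V$. Define
\begin{align*}
\Lambda={}&H\cup\{u\vee u',\ \neg u\vee\neg u'\mid u\in V\}\\
&\cup\{\neg a\vee e\mid e\in E\}\cup\{a\vee\gamma\mid\gamma\in\Gamma\},\\
\Pi={}&\Lambda\cup\Theta.
\end{align*}

Every model of $\Lambda$ extends a model $M$ of $H$, and gives each $u'$ the value
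opposite to that of $u$. Models that extend different models of $H$ are therefore
incomparable. The extensions of a given $M$ are of two kinds.
\begin{enumerate}
\item There is exactly one with $a$ true, which we denote by $M^+$. It makes all of
$E$ true.
\item Those with $a$ false satisfy $\Gamma$. They exist exactly when $M$ is a
candidate that is not good, and they are strictly contained in $M^+$.
\end{enumerate}
The clauses of $\Theta$ remove precisely the models $M^+$ with $M$ bad. It follows
that $M^+$ is a minimal model of $\Pi$ if $M$ is good, and that $M^+$ contains no
model of $\Pi$ if $M$ is bad.

Assume that the QBF is valid. Take $\Delta$ from Lemma~\ref{valid} and let
\[
\Pi'=\Lambda\cup\{\neg a\vee\gamma\mid\gamma\in\Delta\}.
\]
The added clauses exclude $M^+$ for every bad $M$, so every model of $\Pi'$ is a
model of $\Pi$. They keep all models with $a$ false, and they keep $M^+$ for every
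good $M$. Any other model of $\Pi$ is $M^+$ for a candidate $M$ that is not good,
and so it contains a model with $a$ false. By Lemma~\ref{upward},
$\Pi'\equiv_M\Pi$.

Assume that the QBF is not valid, and let $\Psi\equiv_M\Pi$. If $M$ is good, $M^+$
is a minimal model of $\Pi$ and hence satisfies $\Psi$. If $M$ is bad, $M^+$
falsifies $\Psi$ by Lemma~\ref{upward}. In $\Psi$, set $a$ and all of $E$ to true,
replace each $u'$ with $\neg u$, and simplify. We obtain a formula over $V$, with
no more clauses than $\Psi$, that is true in all good models of $H$ and false in
all bad ones. Lemmas~\ref{useless} and~\ref{invalid} give $|\Psi|\ge2^{b-1}$.

For $b\le n$, the length of $\Pi'$ is at most $n^\kappa$ for an absolute constant
$\kappa$. Choosing $b$ as in Theorem~\ref{classical} completes the reduction.
\end{proof}

The formulae of this reduction again have length $O(m\log m)$. Together with the
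upper bound above, this gives the exact complexity of the problem.

\begin{corollary}
Minimization under circumscription is \Sig3-complete for both measures of size. For
every $\eps>0$, the minimum is \Sig3-hard to approximate within $N^{1-\eps}$.
\end{corollary}

In particular, no polynomial-time algorithm with an oracle for circumscriptive
equivalence achieves this factor, unless the polynomial hierarchy collapses. The
removal of redundant clauses is one such algorithm.

\section{Default Logic}

We keep a set of defaults $D$ fixed and minimize the background theory, which is a
set of clauses. Following \cite{Lib05b}, two formulae are \emph{faithfully
equivalent} if they have the same extensions under $D$. They are
\emph{consequence-equivalent} if the disjunctions of their extensions are
classically equivalent. The results of the previous section transfer through a
known simulation of circumscription \cite{Eth87}.

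\begin{lemma}\label{simulate}
Let $D$ contain exactly the defaults $\frac{:\neg u}{\neg u}$ for all variables $u$
of the alphabet, and let $\Pi$ be consistent. Then $\Psi$ is faithfully equivalent
to $\Pi$ if and only if it is consequence-equivalent to $\Pi$, and if and only if
$\Psi\equiv_M\Pi$.
\end{lemma}

\begin{proof}
An extension of a consistent formula is generated by the formula and a maximal set
of negative literals consistent with it. These sets correspond to the minimal
models. A formula together with one such set has the corresponding minimal model as
its only model. Hence the extensions are the complete theories of the minimal
models, and their disjunction has exactly these models. If $\Psi$ is inconsistent,
it has no consistent extension and no minimal model, so all three conditions fail.
\end{proof}

The defaults of this lemma are normal, so it holds equally for Reiter, justified,
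constrained and rational default logic. They are also prerequisite-free, which is
the case in which default logic has the local redundancy property \cite{Lib05b}.

\begin{theorem}
For every $\eps$, the $\eps$-gap problem for the background theory is \Sig3-hard
under faithful equivalence and under consequence-equivalence, in all four
semantics, even if all defaults are normal and prerequisite-free. Minimization
under faithful equivalence is \Sig3-complete for Reiter default logic.
\end{theorem}

\begin{proof}
The formulae built in Theorem~\ref{circ} are consistent, because candidates exist.
Hardness therefore follows from Lemma~\ref{simulate}. Faithful equivalence of two
Reiter default theories is in \Pip2 \cite{Lib05b}, so guessing the smaller
background theory places minimization in \Sig3.
\end{proof}

For arbitrary defaults, consequence-equivalence is in \Pip3 under Reiter semantics
\cite{Lib05b}, and minimization is then in \Sig4. We have not determined whether
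the gap problem is hard for that class, nor the complexity of minimization when the
defaults may be rewritten as well.

\begin{thebibliography}{HPRW96}

\bibitem[Ang88]{Ang88} D. Angluin. Queries and concept learning.
\emph{Machine Learning}, 2, 1988.

\bibitem[Ang90]{Ang90} D. Angluin. Negative results for equivalence queries.
\emph{Machine Learning}, 5, 1990.

\bibitem[BCM26]{BCM26} E. Boros, O. \v{C}epek, and K. Makino. A polynomial time
approximation for the minimization of implication systems and Horn CNFs.
arXiv:2611.20239, 2026.

\bibitem[Ben09]{Ben09} E. Ben-Sasson. Size-space tradeoffs for resolution.
\emph{SIAM Journal on Computing}, 38, 2009.

\bibitem[BG14]{BG14} E. Boros and A. Gruber. Hardness results for approximate pure
Horn CNF formulae minimization. \emph{Annals of Mathematics and Artificial
Intelligence}, 71, 2014.

\bibitem[Bsh96]{Bsh96} N. Bshouty. A subexponential exact learning algorithm for
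DNF using equivalence queries. \emph{Information Processing Letters}, 59, 1996.

\bibitem[BU11]{BU11} D. Buchfuhrer and C. Umans. The complexity of Boolean formula
minimization. \emph{Journal of Computer and System Sciences}, 77, 2011.

\bibitem[EG93]{EG93} T. Eiter and G. Gottlob. Propositional circumscription and
extended closed-world reasoning are $\Pi^p_2$-complete. \emph{Theoretical Computer
Science}, 114, 1993.

\bibitem[Eth87]{Eth87} D. Etherington. Relating default logic and circumscription.
In \emph{Proc.\ IJCAI}, 1987.

\bibitem[Fel09]{Fel09} V. Feldman. Hardness of approximate two-level logic
minimization and PAC learning with membership queries. \emph{Journal of Computer
and System Sciences}, 75, 2009.

\bibitem[GLM$^+$16]{GLM16} M. G\"o\"os, S. Lovett, R. Meka, T. Watson, and
D. Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM Journal on Computing},
45, 2016.

\bibitem[GS99]{GS99} V. Guruswami and M. Sudan. Improved decoding of Reed--Solomon
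and algebraic-geometry codes. \emph{IEEE Transactions on Information Theory}, 45,
1999.

\bibitem[Heg95]{Heg95} T. Heged\H{u}s. Generalized teaching dimensions and the
query complexity of learning. In \emph{Proc.\ COLT}, 1995.

\bibitem[HK93]{HK93} P. Hammer and A. Kogan. Optimal compression of propositional
Horn knowledge bases: complexity and approximation. \emph{Artificial Intelligence},
64, 1993.

\bibitem[HPRW96]{HPRW96} L. Hellerstein, K. Pillaipakkamnatt, V. Raghavan, and
D. Wilkins. How many queries are needed to learn? \emph{Journal of the ACM}, 43,
1996.

\bibitem[HR05]{HR05} L. Hellerstein and V. Raghavan. Exact learning of DNF formulas
using DNF hypotheses. \emph{Journal of Computer and System Sciences}, 70, 2005.

\bibitem[Ila23]{Ila23} R. Ilango. SAT reduces to the minimum circuit size problem
with a random oracle. In \emph{Proc.\ FOCS}, 2023.

\bibitem[ISW03]{ISW03} Y. Ishai, A. Sahai, and D. Wagner. Private circuits:
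securing hardware against probing attacks. In \emph{Proc.\ CRYPTO}, 2003.

\bibitem[Jaa26]{Jaa26} R. Jaakkola. Propositional formula minimization is
$\Sigma^p_2$-complete under many-one reductions. arXiv:2610.34516, 2026.

\bibitem[KPT97]{KPT97} J. Kilian, E. Petrank, and G. Tardos. Probabilistically
checkable proofs with zero knowledge. In \emph{Proc.\ STOC}, 1997.

\bibitem[Lib05a]{Lib05a} P. Liberatore. Redundancy in logic I: CNF propositional
formulae. \emph{Artificial Intelligence}, 163, 2005.

\bibitem[Lib05b]{Lib05b} P. Liberatore. Redundancy in logic III: non-monotonic
reasoning. arXiv preprint, July 2005.

\bibitem[McC80]{McC80} J. McCarthy. Circumscription: a form of non-monotonic
reasoning. \emph{Artificial Intelligence}, 13, 1980.

\bibitem[MS72]{MS72} A. Meyer and L. Stockmeyer. The equivalence problem for
regular expressions with squaring requires exponential space. In
\emph{Proc.\ SWAT}, 1972.

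\bibitem[MU02]{MU02} E. Mossel and C. Umans. On the complexity of approximating the
VC dimension. \emph{Journal of Computer and System Sciences}, 65, 2002.

\bibitem[Qui52]{Qui52} W. V. Quine. The problem of simplifying truth functions.
\emph{American Mathematical Monthly}, 59, 1952.

\bibitem[Rei80]{Rei80} R. Reiter. A logic for default reasoning. \emph{Artificial
Intelligence}, 13, 1980.

\bibitem[Sud97]{Sud97} M. Sudan. Decoding of Reed--Solomon codes beyond the
error-correction bound. \emph{Journal of Complexity}, 13, 1997.

\bibitem[Tse68]{Tse68} G. Tseitin. On the complexity of derivation in propositional
calculus. In \emph{Studies in Constructive Mathematics and Mathematical Logic,
Part II}, 1968.

\bibitem[TUZ07]{TUZ07} A. Ta-Shma, C. Umans, and D. Zuckerman. Lossless condensers,
unbalanced expanders, and extractors. \emph{Combinatorica}, 27, 2007.

\bibitem[Uma99]{Uma99} C. Umans. Hardness of approximating $\Sigma^p_2$
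minimization problems. In \emph{Proc.\ FOCS}, 1999.

\bibitem[Uma01]{Uma01} C. Umans. The minimum equivalent DNF problem and shortest
implicants. \emph{Journal of Computer and System Sciences}, 63, 2001.

\bibitem[Wra76]{Wra76} C. Wrathall. Complete sets and the polynomial-time
hierarchy. \emph{Theoretical Computer Science}, 3, 1976.

\end{thebibliography}

\end{document}
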